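\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{kor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title[Rings of countable Cohen--Macaulay type]{On the classification of Cohen--Macaulay rings of countable representation type}
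\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over an uncountable algebraically closed field of characteristic zero, we determine all complete Cohen--Macaulay local rings which have only countably many indecomposable maximal Cohen--Macaulay modules. In dimension two they are exactly the direct summands of the coordinate rings of chains of planes. In higher dimensions the only non-isolated singularities among them are the hypersurfaces $A_\infty$ and $D_\infty$. To exclude all other rings we construct modules from simpler ones in two ways, by gluing and by universal extension.
\end{abstract}
\maketitle

\section{Introduction}
\noindent A Cohen--Macaulay local ring has \emph{finite} (resp.\ \emph{countable}) \emph{type} if it has finitely (resp.\ at most countably) many indecomposable maximal Cohen--Macaulay modules. Kn\"orrer \cite{Kn} and Buchweitz, Greuel and Schreyer \cite{BGS} proved that the singular hypersurfaces of countable type are the simple singularities and their two non-isolated limits $A_\infty$ and $D_\infty$. The corresponding problem for arbitrary rings goes back to Schreyer's survey \cite{Sc} of 1987, see also \cite[Chapter 14]{LW}:

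\begin{que}\label{q}
Which complete Cohen--Macaulay local rings over an uncountable algebraically closed field have countable type? In particular, which non-isolated singularities occur?
\end{que}

Several partial answers are known. Huneke and Leuschke \cite{HL} showed that the singular locus has dimension at most one. Reduced curves were settled by Karr and Wiegand \cite{KW}. Stone \cite{St} obtained a partial classification of standard graded rings, building on the work of Eisenbud and Herzog \cite{EH} on finite type. Most examples live in dimension two. There the rings of finite type are the quotient singularities \cite{He,Au,Es}, and Schreyer asked whether the remaining rings of countable type are quotients of $A_\infty$ and $D_\infty$. Burban and Drozd \cite{BD} answered this in the negative by gluing cyclic quotient singularities into chains of arbitrary length.

We answer Question \ref{q} completely in characteristic zero, see Theorem \ref{main}. In dimension two the answer is governed by the chains of planes
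\[\Pi_n=k[[z_0,\ldots,z_n]]/(z_iz_j\mid |i-j|\geq 2),\qquad n\geq 1.\]
A surface singularity $R$ has countable type if and only if there is a finite extension $R\subseteq\Pi_n$ which splits as a map of $R$-modules. For $n=1$ this condition describes the quotient singularities. Theorem \ref{surf} also translates it into an explicit condition on the normalization. In dimension at least three, the hypersurfaces above and two threefolds of Auslander and Reiten \cite{AR} turn out to be the only examples. The sufficiency of these conditions rests on earlier work, so that our main task is to construct enough modules over all other rings.

Our constructions resemble those of Weist's paper \cite{We} on quiver representations. He fixes objects without homomorphisms between them and glues copies of them as prescribed by a representation of an auxiliary quiver. The gluing data can be read off from the result, so that the auxiliary problem embeds into the original one. His second construction, which generalizes Ringel's reflection functor \cite{Ri}, extends one object by copies of exceptional ones. The theorems of \cite{We} concern hereditary categories and do not apply here, but both constructions have counterparts.

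In Section \ref{glue} the building blocks are modules on different components of a surface, and we glue them along a star. The auxiliary problem is that of a module with several flags. We use the description of modules through the normalization from \cite{BD}.

In Section \ref{ext} the canonical module $\omega$ takes the role of the exceptional object. We extend the first syzygy of an arc universally by copies of $\omega$, which gives its approximation in the sense of Auslander and Buchweitz \cite{AB}. Over a ring of countable type the result cannot vary with the arc, and this bounds discrepancies from below. In the last section we treat non-reduced curves and assemble the classification.

\section{Recollections and notation}
\subsection{Rings of countable type}
Let $k$ be an uncountable algebraically closed field of characteristic zero. Recall that a variety over $k$ is not a countable union of subvarieties of smaller dimension. Throughout, $(R,\m)$ is a complete Cohen--Macaulay local $k$-algebra with residue field $k$, dimension $d$, multiplicity $e(R)$ and canonical module $\omega$. We write MCM for maximal Cohen--Macaulay. By the Krull--Schmidt theorem, $R$ has countable type if and only if it has countably many MCM modules up to isomorphism. Let $R_{\rm scr}$ and $R_{\rm Ver}$ be the quotients of the power series rings in five and six variables by the $2\times2$ minors of
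\[\begin{pmatrix}x_1&x_2&x_4\\x_2&x_3&x_5\end{pmatrix}\quad\text{and}\quad
\begin{pmatrix}x_1&x_2&x_3\\x_2&x_4&x_5\\x_3&x_5&x_6\end{pmatrix}.\]
These are the cones over the cubic scroll and the Veronese surface. We use the following results.

\begin{thm}\label{known}
\begin{enumerate}
\item If $R$ has countable type, its singular locus has dimension at most one \cite{HL}.
\item A singular hypersurface of dimension $d\geq1$ has countable type if and only if it has an equation $g(x,y)+z_2^2+\cdots+z_d^2$, where $g$ is a simple singularity, $g=y^2$ \textup{(}type $A_\infty$\textup{)} or $g=xy^2$ \textup{(}type $D_\infty$\textup{)}. Its indecomposable MCM modules then have bounded multiplicity \cite{Kn,BGS,LW}.
\item The rings $R_{\rm scr}$ and $R_{\rm Ver}$ have finite type \cite{AR}.
\item A reduced ring of dimension one and of countable type has finite type \cite{KW}. The latter holds if and only if it is regular or birationally dominates a simple plane curve singularity \cite{GK}.
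\end{enumerate}
\end{thm}

\subsection{Sheaves on punctured surfaces}
Let $R$ be reduced with $d=2$. Then $U=\Spec R\setminus\{\m\}$ is a connected scheme of dimension one. Taking global sections identifies the torsion-free coherent sheaves on $U$ with the MCM modules. We say that $U$ has countable type if $R$ does. All schemes $U'$ finite over $U$ which occur below are reduced and without isolated points. Thus the same applies to $U'$ and the semilocal ring $\Gamma(U',\cO)$. The second part of the next lemma is Herzog's argument \cite{He}.

\begin{lem}\label{transfer}
\begin{enumerate}
\item Let $f:U'\to U$ be finite, and either birational or unramified. If $U$ has countable type, so has $U'$.
\item Let $R\subseteq S$ be a finite extension of two-dimensional Cohen--Macaulay rings which splits over $R$. Then every indecomposable MCM $R$-module is an $R$-summand of an indecomposable MCM $S$-module. In particular, if $S$ has countable type, so has $R$.
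\end{enumerate}
\end{lem}
\begin{proof}
If $f$ is birational, $f_*$ is fully faithful on torsion-free sheaves. If $f$ is unramified, the diagonal of $U'\times_UU'$ is open and closed. Hence a torsion-free sheaf $F$ is a summand of $f^*f_*F$ modulo torsion, and $f_*F$ determines $F$ up to finitely many choices. In (2), an MCM $R$-module $M$ is a summand of the $S$-module $\Hom_R(S,M)$, which has depth two.
\end{proof}

\begin{lem}\label{class}
A complete normal surface singularity with countable class group is rational, and its class group is finite.
\end{lem}
\begin{proof}
Let $Y$ be a resolution with exceptional curve $E$. By negative definiteness, the line bundles of degree zero on all components of $E$ inject into the class group. They surject onto $\mathrm{Pic}^0(jE)$, an algebraic group whose dimension is $h^1(\cO_Y)$ for large $j$. Thus $h^1(\cO_Y)=0$. A rational singularity has finite class group by \cite[Section 17]{Li}.
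\end{proof}

We also need four standard facts on a normal surface singularity $A$, see \cite[Chapters 4 and 5]{KM} and \cite[Chapters 2 and 3]{Ko}. If $A$ is rational and Gorenstein, it is klt. If $A$ is klt, then $A=k[[x,y]]^G$ for a finite group acting freely outside the origin. Being klt or log canonical is preserved and reflected by crepant pullback along finite covers. Finally, let $C$ be a reduced divisor, let $\Delta=(1-1/q)C$ and assume that $K_A+\Delta$ is $\mathbb Q$-Cartier. Then the index one cover $A\subseteq A'$ is a cyclic cover with $A'$ normal and Gorenstein, it has ramification index $q$ along $C$, and it is \'etale at all other points of codimension one.

\subsection{Curve sections}
Canonical sheaves of resolutions are defined by Grothendieck duality. A general element of a module is a general $k$-linear combination of fixed generators. Recall that a Cohen--Macaulay local ring of multiplicity at most two has embedding codimension at most one.

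\begin{lem}\label{section}
Let $(A,\n)$ be a reduced Gorenstein local ring of dimension $r\geq1$, essentially of finite type over $R$. Let $Z\to\Spec A$ be a projective resolution with $\n\cO_Z=\cO_Z(-\sum n_iE_i)$, where $\sum E_i$ has simple normal crossings. Let $a_i$ be the coefficient of $E_i$ in the relative canonical divisor. If $a_i\geq(r-2)n_i$ for all $i$, then $e(A)\leq2$. If all these inequalities are strict, $A$ is regular.
\end{lem}
\begin{proof}
Let $A'$ be the quotient of $A$ by $r-1$ general elements of $\n$. By Bertini's theorem, the corresponding sections of $\n\cO_Z$ cut out a regular curve which meets the $E_i$ transversally at general points. Thus $A'$ is reduced, and this curve is its normalization $\tilde A'$. By adjunction, the conductor $\mathfrak c$ is the restriction of $\cO_Z(\sum(a_i-(r-1)n_i)E_i)$. Hence $\mathfrak c\supseteq\n\tilde A'$. If $A'$ is regular, so is $A$. Otherwise $\mathfrak c=\n A'=\n\tilde A'$, which is impossible if all inequalities are strict. Since $A'$ is Gorenstein, we then have
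$e(A)\leq e(A')=\ell(\tilde A'/\mathfrak c)=2\ell(A'/\mathfrak c)=2$.
\end{proof}

\section{Modules obtained by gluing along the conductor}\label{glue}
\noindent In this section $d=2$. In the first two subsections $R$ has countable type. By Theorem \ref{known}(1) it is then reduced. We denote its normalization by $\tilde R$ and that of $U$ by $\nu:\tilde U\to U$. The residue field $K$ at a closed point of $U$ or $\tilde U$ has the form $k((t))$, and global functions take their values in $O=k[[t]]$.

\subsection{The singularities in codimension one}
For a closed point $\p\in U$ with residue field $K$, let $D$ be the quotient of $\tilde R_\p$ by its Jacobson radical. The preimage $S$ of $K\subseteq D$ in $\tilde R_\p$ is the seminormalization of $R_\p$. We call $\p$ a \emph{node} if $R_\p=S$ and $\dim_KD=2$. The node is \emph{split} if $D=K\times K$.

\begin{pro}\label{nodes}
All singular points of $U$ are nodes.
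\end{pro}
\begin{proof}
Suppose that $S\neq R_\p$. By Nakayama's lemma the local $K$-algebra $S/\p S$ is larger than its residue field $K$. Hence there is a surjective $R_\p$-linear derivation $\delta:S\to K$. Let $U_2\to U_1\to U$ be the finite birational maps obtained by replacing $R_\p$ by $S$ and by $S_1=\ker\delta$. With $R_2=\Gamma(U_2,\cO)$, the group $S^\times/S_1^\times R_2^\times$ embeds into $\mathrm{Pic}\,U_1$. The homomorphism
\[S^\times\to K,\qquad u\mapsto\delta(u)/u(\p),\]
is surjective and kills $S_1^\times$. It maps $R_2^\times$ into $t^{-N}O$ for some $N$, because $R_2$ is finite over $R$. As $K/t^{-N}O$ is uncountable, this contradicts Lemma \ref{transfer}. Thus $S=R_\p$.

Now suppose that $r=\dim_KD\geq3$. Let $O_D$ be the integral closure of $O$ in $D$. For $g\in\GL_3(D)$, let $M_g\subseteq\nu_*\cO^3$ consist of the sections whose value in $D^3$ lies in $g^{-1}K^3$. An isomorphism between two such sheaves extends to an element of $\GL_3(\tilde R)$. Therefore $M_g$ determines the lattice $\Lambda=gO_D^3$ up to $\GL_3(K)$.

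Consider the full flags $F_1\subset F_2$ of free summands of $(O_D/t)^3$ with $F_2\cap k^3=0$. Since $r\geq3$, they form a non-empty variety of dimension $3r\geq9$. Lift a basis adapted to such a flag to a basis $b_1,b_2,b_3$ of $O_D^3$ and put
\[\Lambda=t^{-2}O_Db_1+t^{-1}O_Db_2+O_Db_3.\]
Modulo $t$, the lattices $t^2\Lambda$ and $t\Lambda\cap O_D^3$ have images $F_1$ and $F_2$. The condition $F_2\cap k^3=0$ gives $\Lambda\cap K^3=O^3$. So an element of $\GL_3(K)$ which carries one such lattice to another lies in $\GL_3(O)$, and its reduction carries one flag to the other. But the orbits of $\GL_3(k)$ on flags have dimension at most $8$. Hence there are uncountably many $M_g$, a contradiction.
\end{proof}

\subsection{Gluing along a star}
A \emph{branch} is a point $C\in\tilde U$ over a node; we also regard it as a prime divisor of $\tilde R$. Its \emph{partner} $C'$ is the other branch if the node is split, and $C'=C$ otherwise. We identify their residue fields through $K$ in the first case, and by the non-trivial automorphism of $D/K$ in the second.

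Take separate copies of components of $\tilde U$, and glue some disjoint pairs consisting of a copy of $C$ and a copy of $C'$ by these identifications. The resulting scheme is finite and unramified over $U$, and it is \'etale at the glued points. Indeed, after completion the map at a glued point is an isomorphism in the split case, and the base change from $K$ to $D$ in the non-split case.

Fix a factor $A$ of $\tilde R$. Let $C_1,\ldots,C_s$ be its branches, where $s=0$ is allowed. Write $K_j=k((t_j))\supset O_j$ for their residue fields.

\begin{lem}\label{flags}
Up to isomorphism there are only countably many MCM $A$-modules $N$ equipped with a flag of subspaces in each $N\otimes K_j$.
\end{lem}
\begin{proof}
Form a star $U'$. Its centre is the punctured spectrum of $A$, and at each $C_j$ we attach a new copy $U_j$ of the component containing $C_j'$. By Lemma \ref{transfer}, $U'$ has countable type. Given $N$ and $O_j$-lattices $\Lambda_j\subset N\otimes K_j$, glue $N$ to a free sheaf on each $U_j$ by matching the standard basis with a basis of $\Lambda_j$. An isomorphism of glued bundles restricts to each component. On $U_j$ it is an invertible matrix of global functions, so it preserves the standard lattice. Hence there are only countably many tuples $(N,\Lambda_1,\ldots,\Lambda_s)$.

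Now fix $N$, and let $\Lambda_j^0$ be the lattice spanned by its image. This lattice is stable under $\Aut N$. Since $N$ is free at each $C_j$, the map $\End N\to\bigoplus_j\End\Lambda_j^0$ has a cokernel of finite length. So for some $a\geq 1$ the image of $1+\m\End N$ contains the product of the congruence subgroups of level $t_j^a$. Regard flags as flags of summands of $\Lambda_j^0$. Then two tuples of flags which agree modulo the $t_j^a$ are conjugate under $\Aut N$.

To a flag $F_0\subseteq\cdots\subseteq F_l=\Lambda_j^0$ we attach $\Lambda_j=\sum_it_j^{ai}F_i$. Modulo $t_j^a$, the module $F_i$ agrees with $t_j^{-ai}\Lambda_j\cap\Lambda^0_j$. Thus, for flags of given lengths, the orbit of the lattices determines the orbit of the flags.
\end{proof}

\begin{defi}
Let $A=k[[x,y]]^G$, where $G\subset\GL_2(k)$ is finite and acts freely outside the origin. Let $\tilde C$ be the preimage in the plane of the union of the branches of $A$. We call $A$
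\begin{itemize}
\item an \emph{end} if $\tilde C=\{y=0\}$ and $G$ is diagonal;
\item a \emph{link} if $\tilde C=\{xy=0\}$ and $G$ is diagonal;
\item a \emph{fold} if $\tilde C=\{xy=0\}$ and $G$ interchanges the two axes.
\end{itemize}
\end{defi}

In the next proof, flags encode a ramified cover, as they do for parabolic bundles \cite{Bi}.

\begin{pro}\label{lc}
If $R$ is normal, it is a quotient singularity. Otherwise every factor $A$ of $\tilde R$ is an end, a link or a fold.
\end{pro}
\begin{proof}
By Lemmas \ref{flags} and \ref{class}, the class group of $A$ is finite. Put $C=\sum C_j$ and fix $q\geq2$. Let $A'$ be the index one cover of $(A,(1-1/q)C)$, with Galois group $H$, and let $\mathfrak r$ be the radical ideal of the preimage of $C$. For a reflexive $A'$-module $F$ of rank one, the submodules $\mathfrak r^iF$ with $0\leq i<q$ induce flags in the spaces $F\otimes_AK_j$.

On the punctured spectrum, the natural map $A'\otimes_AF\to\bigoplus_{h\in H}h^*F$ identifies its target with
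\[\sum_{i=0}^{q-1}\mathfrak r^{-i}\otimes_A\mathfrak r^iF.\]
This is clear away from $C$. Along $C$ it may be checked after \'etale base change, for the cover $u^q=v$ with $F$ trivial. There the elements $u^{-i}\otimes u^i$ are mapped to the columns of the Vandermonde matrix of the $q$-th roots of unity, and these form a basis.

Thus the $A$-module $F$ with its flags determines $\bigoplus h^*F$, and hence determines $F$ up to finitely many choices. By Lemmas \ref{flags} and \ref{class}, $A'$ is rational. Being Gorenstein, it is klt. So $(A,(1-1/q)C)$ is klt for every $q$. It follows that $A=k[[x,y]]^G$ and that $(A,C)$ is log canonical.

If $R$ is not normal, then $C\neq0$ because $U$ is connected. The plane curve $\tilde C$ is log canonical, hence smooth or an ordinary node. In the first case, take as coordinates a semi-invariant equation of $\tilde C$ and a complementary semi-invariant. In the second case, take equations of the two components which are semi-invariant for their stabilizer. If $G$ interchanges the components, take one of the equations to be a translate of the other. In these coordinates $G$ has the required form.
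\end{proof}

\subsection{Chains of planes}
The ring $\Pi_n$ is Cohen--Macaulay. Its $l$-th plane has coordinates $z_{l-1},z_l$, and it meets the next plane in the $z_l$-axis, which is a split node. For $i\leq j$ and integers $a_i,\ldots,a_{j-1}$, consider the tuples $(f_i,\ldots,f_j)$ of functions on the planes $i,\ldots,j$ which satisfy $f_l=z_l^{a_l}f_{l+1}$ on the $z_l$-axis. They form a torsion-free sheaf on the punctured spectrum, which we call an \emph{interval sheaf}. The next statement is due to Burban and Drozd \cite{BD}. We include a short proof.

\begin{pro}\label{chain}
Every MCM $\Pi_n$-module is a direct sum of interval sheaves. In particular, $\Pi_n$ has countable type.
\end{pro}
\begin{proof}
A torsion-free sheaf is given by a free module on each plane and, at each node, a subspace of the sum $V\oplus V'$ of the two fibres which projects onto both. Such a subspace amounts to an isomorphism between a quotient of $V$ and a quotient of $V'$. We use induction on $n$, the case $n=1$ being clear. Thus the data on the first $n-1$ planes form a sum $M$ of interval sheaves. Put $z=z_{n-1}$, $O=k[[z]]$ and $K=k((z))$.

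Let $L,L'$ be interval sheaves ending at the plane $n-1$, with exponents $a_l,a'_l$. We restrict homomorphisms $L\to L'$ to the $z$-axis. Every element of $zO$ occurs, since it extends by zero to the earlier planes. We claim that $1$ occurs, possibly after interchanging $L$ and $L'$. Put $a_{i-1}=\infty$ for an interval starting at $i$. If $L\neq L'$, let $l$ be the largest index with $a_l\neq a'_l$, say $a_l<a'_l$. Multiply by $1$ on the planes after $l$, by $z_l^{a'_l-a_l}$ on the plane $l$ (where $z_l^\infty=0$), and by $0$ on the others. This proves the claim.

So, for a suitable order of the summands, $\Aut M$ induces on $V=K^r$ all invertible diagonal and all elementary matrices over $O$ which are upper triangular modulo $z$. These generate the Iwahori subgroup $I_r$. The automorphisms of the free module on the last plane induce $\GL_{r'}(O)$ on $V'=K^{r'}$. By the Bruhat decomposition modulo $z$, followed by a congruence transformation, we can make the kernels of both quotient maps coordinate subspaces. What remains is an element of some $\GL_w(K)$ up to $I_w\times\GL_w(O)$. By the affine Bruhat decomposition it can be made diagonal with powers of $z$ as entries. This decomposes the sheaf into interval sheaves.
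\end{proof}

We can now describe all surface singularities of countable type.

\begin{thm}\label{surf}
For $d=2$ the following are equivalent.
\begin{enumerate}
\item $R$ has countable type.
\item Either $R$ is a quotient singularity, or $R$ is reduced with only nodes in codimension one, every factor of $\tilde R$ is an end, a link or a fold, and at least one is an end.
\item For some $n$ there is a finite extension $R\subseteq\Pi_n$ which splits over $R$.
\end{enumerate}
\end{thm}
\begin{proof}
The implication $(3)\Rightarrow(1)$ follows from Proposition \ref{chain} and Lemma \ref{transfer}. A quotient singularity satisfies (3) with $n=1$. By Propositions \ref{nodes} and \ref{lc}, we may therefore assume that $U$ has only nodes and consists of ends, links and folds. It remains to show that (1) fails if there is no end, and that (3) holds if there is one.

For a branch $C$ on a link, let $C^\dagger$ be the other branch of that link. On a fold put $C^\dagger=C$, and on an end leave $C^\dagger$ undefined. If $C$ lies on $k[[x,y]]^G$, let $A_C$ be the invariant ring of the diagonal subgroup of $G$. Its punctured spectrum is \'etale over $\tilde U$. One of its axes, the \emph{entry}, maps to $C$. The other, the \emph{exit}, maps to $C^\dagger$ if this is defined. In both cases the residue field is preserved. The partial map $C\mapsto(C^\dagger)'$ is injective. Following it, we glue the exit of a copy of $A_C$ to the entry of a copy of $A_{(C^\dagger)'}$.

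If there is no end, this map is a permutation. Going around an orbit twice gives a closed cycle $U'$, finite and unramified over $U$. Glue trivial line bundles on its components by $\lambda\in k^\times$ at one node and by $1$ at the others. Comparing constant terms of units shows that $\lambda$ is determined by the resulting bundle. So (1) fails by Lemma \ref{transfer}.

If there is an end with branch $C_0$, start with a copy of it, attach $A_{C_0'}$ and continue. As $C_0'$ is not in the image of the partial map, the process stops at an end. We obtain a chain $U'$ with $n$ components. Every point of $U'$ over a node is a glued point, so $U'\to U$ is finite \'etale. It is surjective since $U$ is connected. Hence the trace splits $R\subseteq B=\Gamma(U',\cO)$.

Write the $i$-th component as $k[[x_i,y_i]]^{G_i}$ with $G_i$ diagonal. Let its axes have coordinates $x_i^{p_i}$ and $y_i^{q_i}$, the $y_i$-axis being glued to the $x_{i+1}$-axis. After multiplying $x_{i+1}$ by a unit of $k[[x_{i+1}^{p_{i+1}}]]$, the gluing is $y_i^{q_i}=x_{i+1}^{p_{i+1}}$. Choose $N$ divisible by all $p_i,q_i$ and substitute $x_i=z_{i-1}^{N/p_i}$ and $y_i=z_i^{N/q_i}$. Then $B\subseteq\Pi_n$ is the closed span of the monomials whose exponents lie in certain subgroups of finite index in $\mathbb Z^2$, one for each plane. Each subgroup meets each axis in $N\mathbb Z$. Thus $\Pi_n$ is finite over $B$, and the remaining monomials span a complementary $B$-module. This proves (3).
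\end{proof}

\begin{ex}
The singularity $A_\infty=\Pi_2$ consists of two ends, and $D_\infty$ of one end with a non-split node. The surface $xyz=0$ consists of three links and has uncountable type. Next, take a plane with $s$ lines through the origin and attach a further plane along each line. The result has countable type exactly for $s\leq2$, although $\mathrm{Pic}\,U=\mathbb Z^s$ for all $s$. For $s=3$ the obstruction in Lemma \ref{flags} is given by three full flags in $k^3$, that is, by the imaginary root of the quiver $\tilde E_6$.
\end{ex}

\section{Extending modules by the canonical module}\label{ext}
\noindent In this section $d\geq3$ and $R$ has countable type. By Theorem \ref{known}(1), $R$ is a normal domain. We regard $\omega$ and $L=\Hom(\omega,R)=(R:\omega)$ as fractional ideals, and we let $T\to\Spec R$ be the blow-up of $L$.

A \emph{model} is a projective resolution $Y\to\Spec R$ on which $\m$ and $L$ generate invertible sheaves and whose closed fibre has simple normal crossings. Models exist by Hironaka's theorem. The canonical sheaf $\omega_Y$ agrees generically with $\omega$, so it is a sheaf of rational functions. For a component $E$ of the closed fibre we put
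\[n_E=\ord_E(\m),\qquad a_E=-\ord_E(L\omega_Y).\]
The generators of $L$ and of $\m$ define two maps $f_L$ and $f_\m$ from $E$ to projective spaces. The first one is the map $E\to T$.

\subsection{The module attached to an arc}
\begin{pro}\label{arc}
We have $a_E\geq(d-3)n_E$. Moreover:
\begin{enumerate}
\item If equality holds, $f_L$ is generically finite onto its image.
\item If equality holds and $d\geq4$, the same is true for $f_\m$.
\item If $E$ is contracted to a closed point $y\in T$, then $a_E\geq(d-3)n_E+\ord_E(\m_y)$.
\end{enumerate}
\end{pro}
\begin{proof}
Write $n=n_E$, $a=a_E$, $c=d-1$, $O=k[[t]]$ and $K=k((t))$.

\emph{Step 1: a family of arcs.} Choose an affine open $Y_0\subset Y$ meeting $E$ such that $Y\to\Spec R$ is an isomorphism at the points of $Y_0\setminus E$. After shrinking, $B=E\cap Y_0$ has an equation $t$, and there are functions $y_1,\ldots,y_c$ on $Y_0$ which restrict to \'etale coordinates on $B$. They identify the completion of $\cO(Y_0)$ along $B$ with $\cO(B)[[t]]$. Evaluation at $b\in B(k)$ gives an arc $\gamma_b:R\to O$ with $\m O=t^nO$. Thus
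\[\varphi_b:F=R^n\to O,\qquad (u_0,\ldots,u_{n-1})\mapsto\sum\gamma_b(u_i)t^i,\]
is a surjection of $R$-modules. For a $k$-derivation $\theta:R\to O$ over $\gamma_b$ put $\hat\theta(u)=\sum\theta(u_i)t^i$. This map is $R$-linear on $\ker\varphi_b$ and defines a class $[\theta]\in\Ext^1_R(O,O)$. A tangent vector of $B$ at $b$ yields such a derivation, with values in $t^nO$, and $\hat\theta$ is the corresponding derivative of $\varphi_b$.

\emph{Step 2: rigidity.} We claim that $b$ can be chosen with the following property:
\begin{itemize}
\item[$(*)$] For every MCM module $X$, every map $\pi:X\to\ker\varphi_b$ and every tangent vector $\theta$ at $b$, there is $\psi:X\to F$ with $\varphi_b\psi=\hat\theta\pi$.
\end{itemize}
As there are countably many $X$, it suffices to find a dense open set of points $b$ for each of them. Choose $0\neq h\in R$ such that $h\cdot\mathrm{id}_X$ factors through a free module, and let $N=\ord_Eh$. Composition with $\varphi_b$ is a regular family of linear maps
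\[\Hom_R(X,F)\otimes R/\m^N\longrightarrow\Hom_k(X/\m^NX,O/t^N)\]
between finite-dimensional spaces. Take $b$ such that its rank is maximal and $\gamma_b(h)$ has order $N$. Near $b$ the kernels form a vector bundle. Differentiating a local section through $\pi$ gives $\psi$ such that the $R$-linear map $\hat\theta\pi-\varphi_b\psi$ has values in $t^NO=hO$. This map factors through a free module and hence lifts along $\varphi_b$. Correcting $\psi$ by the lift proves the claim.

We fix such a point $b$ and drop it from the notation. After an affine change of coordinates the $y_i$ vanish at $b$, and we may prescribe the direction of any one $\partial/\partial y_i$. Let $\theta_i=\gamma\circ\partial/\partial y_i$ and $\p=\ker\gamma$. Since $O$ is finite over the complete ring $R$, we have $\cO_{Y,b}/(y_1,\ldots,y_c)=O$. Thus $R_\p$ is regular, with parameters $y_1,\ldots,y_c$ and residue field $K$. The algebra $\Ext_{R_\p}(K,K)$ is the exterior algebra on $\Hom(\p/\p^2,K)$, and $[\theta]$ corresponds to the restriction of $\theta$ to $\p$.

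Let $\Omega$ generate $\omega_Y$ at $b$. Duality for $Y\to\Spec R$ gives $\Ext^c_R(O,\omega)=\Ext^c_Y(O,\omega_Y)$. This is a free $O$-module of rank one. Its generator $\eta$ is the class of the map which sends the top generator of the Koszul complex on $y_1,\ldots,y_c$ to $\Omega$. The other groups $\Ext^i_R(O,\omega)$ vanish.

\emph{Step 3: the universal extension.} Let $G$ be a minimal free $R$-resolution of $O$ and put $P'_j=\Hom(G_{c-j},\omega)$. The only homology of $P'$ is $O\eta$ in degree zero. The module $Z_0$ of cycles in that degree is the $\omega$-dual of the $c$-th syzygy of $O$, so it is MCM. Lift $u\mapsto\varphi(u)\eta$ to $\lambda:F\to Z_0$ and define
\[X=\{(u,v)\in F\oplus P'_1\mid\lambda(u)=\partial v\}.\]
This is the kernel of a surjection onto $Z_0$, and hence it is MCM. We get a resolution
\[P:\quad0\to P'_c\to\cdots\to P'_2\xrightarrow{\ \partial\ }X\xrightarrow{\ \pi\ }F\]
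of $O$, together with a quasi-isomorphism $P\to P'$ which is the identity in degrees at least two. By $(*)$ there is $\psi:X\to F$ with $\varphi\psi=\hat\theta_1\pi$. Put $\sigma=\psi\partial:P'_2\to\ker\varphi$.

\emph{Step 4: a Yoneda product.} The complex $P_\p$ is a free resolution of $K$, and $\psi$ lifts a cocycle representing $[\theta_1]$. Therefore $\hat\theta_2\sigma$ represents $\pm[\theta_2][\theta_1]$. It takes the value $\pm1$ on the Koszul class
\[y_1\wedge y_2\in H_2(P\otimes K)=H_2(P'\otimes K)=\Ext^{c-2}_{R_\p}(K,K)\otimes\Omega.\]
By the self-duality of the Koszul complex and the choice of $\eta$, this class is $\pm[\theta_3]\cdots[\theta_c]\otimes\Omega$. The derivations $t^{-n}\theta_i$ have values in $O$. So the product of their classes for $3\leq i\leq c$ is represented by a map $G_{c-2}\to O$; for $c=2$ this is the augmentation. Let $\zeta_l\in O$ be its values on a basis. The same basis writes $P'_2$ as a sum of copies of $\omega$, and on the $l$-th copy $\sigma$ is multiplication by a vector $\sigma_l\in L^{\oplus n}$. We obtain
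\[\pm1=t^{(c-2)n}\sum_l\zeta_l\,\hat\theta_2(\Omega\sigma_l).\]
Let $s\in L$ generate $L\cO_Y$ at $b$. Then $s\Omega$ is a unit of $R_\p$ whose image in $K$ has order $-a$. Since $\hat\theta_2$ is linear on $(\ker\varphi)_\p$, we have $\hat\theta_2(\Omega\sigma_l)=\gamma(s\Omega)\,\hat\theta_2(\sigma_l/s)$. Comparing orders gives
\begin{equation}\label{ineq}
a\geq(d-3)n+\min_{u\in L}\ord_t\theta_2(u/s).
\end{equation}

\emph{Step 5: conclusion.} The functions $u/s$ are regular at $b$, so the minimum is non-negative. If $f_L$ is not generically finite, we take $\partial/\partial y_2$ in the kernel of its differential at $b$. Then the minimum is positive, which proves (1). In case (3) we have $u/s\in k+\m_y$, so that the minimum is at least $\ord_E(\m_y)$.

Finally, let $d\geq4$ and suppose that $f_\m$ is not generically finite. Take $\partial/\partial y_3$ in the kernel of its differential. Then there is $\mu\in k$ with $\theta_3(x)\equiv\mu\gamma(x)$ modulo $t^{n+1}$ for all $x\in\m$. Hence the derivation $\theta_3-\frac\mu n\,t\frac{d}{dt}\circ\gamma$ has values in $t^{n+1}O$, and it agrees with $\theta_3$ on $\p$. Using it in Step 4 improves \eqref{ineq} by one. This proves (2).
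\end{proof}

\subsection{Rings which are not Gorenstein}
Assume now that $R$ is not Gorenstein, so that $\omega L\subseteq\m$. We first study a general anticanonical divisor, following Reid's strategy for threefolds \cite{Re}.

\begin{lem}\label{three}
We have $d=3$, the module $L$ has exactly three minimal generators, and every model has a component $E$ with $a_E=0$.
\end{lem}
\begin{proof}
Fix a model $Y$. For general $s\in L$ put $I=s\omega$. Then $R/I$ is Gorenstein of dimension $d-1$. By Bertini's theorem, the divisor $D$ of $s$ as a section of $L\cO_Y$ is regular, transversal to the closed fibre and without exceptional components. Thus $R/I$ is reduced and $D$ is a resolution of it. By adjunction, the coefficient of $E\cap D$ in the relative canonical divisor is $a_E$. Lemma \ref{section} and Proposition \ref{arc} give $e(R/I)\leq2$.

Let $R'$ be the quotient of $R$ by $d-1$ general elements of $\m$. This is a reduced curve which is not Gorenstein, and $IR'$ is a canonical ideal of it. If $R/I$ were regular, $IR'$ would be the maximal ideal $\m'$. Then $\End(\m')=R'$, whereas $\End(\m')=(R':\m')\neq R'$ for a singular curve. So $R/I$ is singular, and by Lemma \ref{section} some $E$ satisfies $a_E=(d-3)n_E$. Write $n=n_E$.

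Suppose that $d\geq4$. Then $f_L$ and $f_\m$ are generically finite on $E$. In particular, the normalization $\tilde R'$, viewed as a curve in $Y$, meets $E$. Its canonical module is
\[(\omega_{R'}:\tilde R')=(R':\tilde R')\,\omega_{R'}\subseteq\m\tilde R'\omega_{R'}.\]
By adjunction this gives $\ord_E\omega_Y+(d-1)n\geq\ord_E\omega+n$, and hence
\[\ord_E(\omega L)\leq(d-2)n-a_E=n.\]
Choose $w\in\omega$ with $\ord_E(wL)=n$. The elements of $wL$, as sections of $\m\cO_Y|_E$, define the map $f_L$ outside a fixed divisor.

Now take $s$ general with respect to $w$, and let $E'$ be a component of $E\cap D$. It has dimension $d-2$, it is not contained in the fixed divisor, and $f_L$ is generically finite on it. So $wL$ spans a space of dimension at least $d-1$ in $H^0(E',\m\cO_Y|_{E'})$. The map from $\m$ to this space kills $I+\m^2$. As $R/I$ has embedding dimension at most $d$, its quotient by the ideal $J=(wL+I)/I$ has dimension at most one.

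On the other hand, the divisorial ideals $wL$ and $s\omega$ have no common component, so $J\cong L/Rs$. A minimal prime $\mathfrak q$ of $wL+I$ has height at least $d-1\geq3$ in $R$. Since $L$ is reflexive, $(L/Rs)_{\mathfrak q}$ has depth at least two. But $J_{\mathfrak q}$ is a proper ideal of finite colength in a ring of depth at least two, so it has depth one. This contradiction shows that $d=3$, and therefore $a_E=0$.

Now $L/Rs$ is an MCM module of rank one over $R/I$, so it has at most $e(R/I)=2$ generators. Thus $L$ has at most three. It needs three because $f_L(E)$ is a surface.
\end{proof}

The next proof uses the approximation complex of Herzog, Simis and Vasconcelos \cite{HSV}.

\begin{lem}\label{blowup}
The closed fibre of $T$ is, as a scheme, a plane $P=\PP^2$, and $\omega_T\cong\cO_T(-1)$. Along $P$ the scheme $T$ is regular except at finitely many hypersurface singularities.
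\end{lem}
\begin{proof}
Let $T'\subset\PP^2_R$ be the projective spectrum of the symmetric algebra of $L$. Its closed fibre is $P=\PP^2$. The kernel $Z$ of $R^3\to L$ is MCM, and the kernel of the induced map $\Lambda^2R^3\to R^3\otimes L$ is $(R:L)=\omega$. The Koszul complex on the homogeneous coordinates restricts to a complex
\[0\to\omega\otimes\cO(-2)\to Z\otimes\cO(-1)\to\cO\to\cO_{T'}\to0\]
on $\PP^2_R$. Over the regular locus of $R$ this is the Koszul resolution of a section. The complement has codimension at least two, so the complex is exact by the acyclicity lemma. Therefore $T'$ is Cohen--Macaulay of pure codimension two. Dualizing into $\omega\otimes\cO(-3)$ shows that $\omega_{T'}$ is a quotient of $\cO_{T'}(-1)$. Being faithful, it equals this sheaf. Over the regular locus of $R$, the resulting isomorphism $\omega\cong L^{-1}$ is the natural one up to a unit of $R$.

One component of $T'$ is $T$. Any other one is the preimage in $\PP^2_R$ of a curve of singularities, and so contains $P$. Let $A$ be the local ring of $T'$ at the generic point of $P$. The divisor $E$ of Lemma \ref{three} dominates $P$, so $P\subset T$. Let $\tilde A$ be the normalization of the corresponding local ring of $T$. Its canonical module is $\Hom_A(\tilde A,A)\otimes\cO(-1)$. Thus $a_E=0$ implies that some homomorphism $\tilde A\to A$ sends $1$ to a unit. This forces $A=\tilde A$. Hence $T'=T$, and $T$ is regular at the generic point of $P$.

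For every model $Y$, the numbers $a_E$ are now coefficients of the relative canonical divisor of $Y\to T$. We apply Lemma \ref{section} to the other local rings of $T$ along $P$, using models on which their maximal ideals become invertible. At the generic point of a curve, Proposition \ref{arc}(1) gives $a_E>0$, so $T$ is regular there. At a closed point $y$, Proposition \ref{arc}(3) gives $a_E\geq\ord_E(\m_y)$, so the multiplicity is at most two.
\end{proof}

We finish with a computation of the conormal sheaf, of the kind used for contractions of Gorenstein threefolds in \cite{Cu}.

\begin{thm}\label{high}
A ring of countable type and dimension $d\geq3$ is a hypersurface, or it is isomorphic to $R_{\rm scr}$ or $R_{\rm Ver}$.
\end{thm}
\begin{proof}
If $R$ is Gorenstein, then $T=\Spec R$ and Proposition \ref{arc}(3) gives $a_E\geq(d-2)n_E$. By Lemma \ref{section} we have $e(R)\leq2$, so $R$ is a hypersurface.

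Otherwise let $\cI=\m\cO_T$ be the ideal of $P$. On the regular locus of $T$, adjunction gives $\cI/\cI^2\cong\cO_P(2)$. At a singular point we may write the completed local ring as $k[[x,y,z,w]]/(xf+yg)$ with $\cI=(x,y)$. The restrictions $\bar f,\bar g\in k[[z,w]]$ cut out the singular points of $T$ on $P$, so they form a regular sequence. Hence the graded ring of $\cI$ is locally $k[[z,w]][x,y]/(x\bar f+y\bar g)$, the Rees algebra of $(\bar f,\bar g)$. It follows that
\[\cI^j/\cI^{j+1}\cong\cJ^j(2j)\qquad(j\geq0),\]
where $\cJ$ is the ideal of a finite local complete intersection in $P$, say of length $\ell$. The multiplicity of $R$ is the degree of the exceptional divisor of the blow-up of $\cI$, which is $4-\ell$. Since $R$ is not Gorenstein, we have $e(R)\geq3$ and thus $\ell\leq1$.

For $\ell\leq1$ all groups $H^1(P,\cJ^j(2j))$ vanish. The theorem on formal functions gives $H^1(T,\cI^j)=0$. So the filtration $F^j=H^0(T,\cI^j)$ of $R$ has the graded ring
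\[G=\bigoplus_jH^0(P,\cJ^j(2j)).\]
This is the homogeneous coordinate ring of the Veronese surface if $\ell=0$, and of the cubic scroll if $\ell=1$. It is generated in degree one, so $F^j=\m^j+F^N$ for all $N\geq j$. The filtration is separated, and Chevalley's lemma gives $F^j=\m^j$. Thus $\gr_\m R=G$.

The module $T^1(G)$ of first order deformations vanishes in positive degrees. For the Veronese cone it is zero by \cite{Sl}. For the scroll, every deformation perturbs the defining matrix, by the Hilbert--Burch theorem. Changes of coordinates reduce a perturbation to the difference of the two entries $x_2$, and row and column operations change this difference by arbitrary multiples of the five variables. So $T^1(G)$ is concentrated in degree $-1$.

Now present $R$ by power series whose initial forms are the quadrics defining $G$. Suppose that they agree with these quadrics below order $j+2$, where $j\geq1$. Since the syzygies lift, their terms of order $j+2$ define an element of $T^1(G)_j=0$. So these terms can be removed by a change of coordinates and generators. The changes converge, and $R$ is the completion of $G$.
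\end{proof}

\section{Non-reduced curves and the classification}
\noindent It remains to treat non-reduced curves. We meet the same three rings which Leuschke and Wiegand \cite{LW2} found for bounded type, and we use the classical method of overrings, see \cite[Chapters 3 and 4]{LW}.

\begin{pro}\label{curves}
A non-reduced ring of dimension one has countable type if and only if it is $A_\infty$, $D_\infty$ or $k[[x,y,z]]/(xy,yz,z^2)$.
\end{pro}
\begin{proof}
Let $R$ have countable type and let $x$ generate a reduction of $\m$. Then $R$ is free of rank $e=e(R)$ over $O=k[[x]]$. Put $K=k((x))$.

The finite overring $S=R[\m/x]$ satisfies $\m S=xS$. Each two-dimensional subspace of $S/xS$ containing a unit has as preimage an MCM $R$-module which generates $S$. Isomorphisms between these modules are given by units of $S$. The subspaces form a variety of dimension $2(e-2)$, and the orbits have dimension at most $e-1$. Hence $e\leq3$. If $e=2$, we get $A_\infty$.

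Let $e=3$. There is no $O$-order $S\subset R\otimes K$ with $R\subseteq O+x^2S$. Otherwise the overrings $O+Oxs+x^2S$, for $s\in S$, would form an uncountable family, and distinct overrings are not isomorphic as modules. If the nilradical $\n$ had rank two, $S=R[\n/x^2]$ would be such an order. So $R\otimes K=K\times K[\varepsilon]/(\varepsilon^2)$, and we may assume that $\n=O\varepsilon$. With $f=(1,0)$ we have
\[R=O\oplus O(x^jf+a\varepsilon)\oplus O\varepsilon,\qquad j\geq1,\ a\in K.\]
If $j\geq2$, the order $S=O+Of+Ox^{-N}\varepsilon$ gives a contradiction for large $N$. Thus $j=1$, and closure under multiplication forces $xa\in O$. If $a\in O$, we obtain the third ring. Otherwise $y=xf+a\varepsilon$ generates $R$ over $O$, and $R=O[y]/(y^2(y-x))$ is $D_\infty$.

Conversely, these descriptions show that the third ring is a finite birational extension of $D_\infty$. So all three have countable type by Theorem \ref{known}(2).
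\end{proof}

An Artinian ring $R$ of embedding dimension at least two has uncountably many ideals, and hence uncountably many cyclic modules. The rings $k[x]/(x^n)$ have finite type. Together with Theorems \ref{known}, \ref{surf}, \ref{high} and Proposition \ref{curves}, this answers Question \ref{q}.

\begin{thm}\label{main}
Let $k$ be an uncountable algebraically closed field of characteristic zero. A complete Cohen--Macaulay local $k$-algebra $R$ with residue field $k$ and dimension $d$ has countable type if and only if it is regular or one of the following holds:
\begin{enumerate}
\item $d=0$ and $R\cong k[x]/(x^n)$;
\item $d=1$, and $R$ birationally dominates a simple plane curve singularity or is one of $A_\infty$, $D_\infty$ and $k[[x,y,z]]/(xy,yz,z^2)$;
\item $d=2$, and there is a finite extension $R\subseteq\Pi_n$ which splits over $R$;
\item $d\geq3$, and $R$ is a simple hypersurface singularity, $A_\infty$, $D_\infty$, $R_{\rm scr}$ or $R_{\rm Ver}$.
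\end{enumerate}
\end{thm}

Huneke and Leuschke \cite{HL} raised the problem of describing the localizations of such a ring along its singular locus. The second part of the following corollary does this.

\begin{kor}
Let $R$ have countable type.
\begin{enumerate}
\item The indecomposable MCM $R$-modules have bounded multiplicity.
\item For every prime $\p\neq\m$, the ring $R_\p$ is regular or a hypersurface whose tangent cone is a non-degenerate quadric.
\end{enumerate}
\end{kor}
\begin{proof}
For $d=2$, part (1) follows from Lemma \ref{transfer}(2) and Proposition \ref{chain}, and part (2) from Proposition \ref{nodes}. In the other dimensions $R$ is an isolated singularity of finite type, $A_\infty$, $D_\infty$ or a birational extension of the curve $D_\infty$. Here (1) follows from Theorem \ref{known}, and (2) can be read off from the equations.
\end{proof}

The converse of (1) is not proved here. Our arguments also depend on characteristic zero, through resolution of singularities and index one covers.

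\begin{thebibliography}{BGS}
\bibitem[Au]{Au} M. Auslander, \emph{Rational singularities and almost split sequences}, Trans. Amer. Math. Soc. 293 (1986).
\bibitem[AB]{AB} M. Auslander, R.-O. Buchweitz, \emph{The homological theory of maximal Cohen--Macaulay approximations}, M\'em. Soc. Math. France 38 (1989).
\bibitem[AR]{AR} M. Auslander, I. Reiten, \emph{The Cohen--Macaulay type of Cohen--Macaulay rings}, Adv. Math. 73 (1989).
\bibitem[Bi]{Bi} I. Biswas, \emph{Parabolic bundles as orbifold bundles}, Duke Math. J. 88 (1997).
\bibitem[BGS]{BGS} R.-O. Buchweitz, G.-M. Greuel, F.-O. Schreyer, \emph{Cohen--Macaulay modules on hypersurface singularities II}, Invent. Math. 88 (1987).
\bibitem[BD]{BD} I. Burban, Yu. Drozd, \emph{Maximal Cohen--Macaulay modules over non-isolated surface singularities and matrix problems}, Mem. Amer. Math. Soc. 248 (2017).
\bibitem[Cu]{Cu} S. D. Cutkosky, \emph{Elementary contractions of Gorenstein threefolds}, Math. Ann. 280 (1988).
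\bibitem[EH]{EH} D. Eisenbud, J. Herzog, \emph{The classification of homogeneous Cohen--Macaulay rings of finite representation type}, Math. Ann. 280 (1988).
\bibitem[Es]{Es} H. Esnault, \emph{Reflexive modules on quotient surface singularities}, J. Reine Angew. Math. 362 (1985).
\bibitem[GK]{GK} G.-M. Greuel, H. Kn\"orrer, \emph{Einfache Kurvensingularit\"aten und torsionsfreie Moduln}, Math. Ann. 270 (1985).
\bibitem[He]{He} J. Herzog, \emph{Ringe mit nur endlich vielen Isomorphieklassen von maximalen, unzerlegbaren Cohen--Macaulay-Moduln}, Math. Ann. 233 (1978).
\bibitem[HSV]{HSV} J. Herzog, A. Simis, W. Vasconcelos, \emph{Approximation complexes of blowing-up rings}, J. Algebra 74 (1982).
\bibitem[HL]{HL} C. Huneke, G. Leuschke, \emph{Local rings of countable Cohen--Macaulay type}, Proc. Amer. Math. Soc. 131 (2003).
\bibitem[KW]{KW} R. Karr, R. Wiegand, \emph{Direct-sum behavior of modules over one-dimensional rings}, in: Commutative Algebra: Noetherian and Non-Noetherian Perspectives, Springer, 2011.
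\bibitem[Kn]{Kn} H. Kn\"orrer, \emph{Cohen--Macaulay modules on hypersurface singularities I}, Invent. Math. 88 (1987).
\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.
\bibitem[KM]{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem[LW1]{LW} G. Leuschke, R. Wiegand, \emph{Cohen--Macaulay representations}, Amer. Math. Soc., 2012.
\bibitem[LW2]{LW2} G. Leuschke, R. Wiegand, \emph{Local rings of bounded Cohen--Macaulay type}, Algebr. Represent. Theory 8 (2005).
\bibitem[Li]{Li} J. Lipman, \emph{Rational singularities, with applications to algebraic surfaces and unique factorization}, Publ. Math. IH\'ES 36 (1969).
\bibitem[Re]{Re} M. Reid, \emph{Young person's guide to canonical singularities}, Proc. Sympos. Pure Math. 46 (1987).
\bibitem[Ri]{Ri} C. M. Ringel, \emph{Reflection functors for hereditary algebras}, J. London Math. Soc. 21 (1980).
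\bibitem[Sl]{Sl} M. Schlessinger, \emph{Rigidity of quotient singularities}, Invent. Math. 14 (1971).
\bibitem[Sc]{Sc} F.-O. Schreyer, \emph{Finite and countable CM-representation type}, Lecture Notes in Math. 1273, Springer, 1987.
\bibitem[St]{St} B. Stone, \emph{Non-Gorenstein isolated singularities of graded countable Cohen--Macaulay type}, arXiv:1307.6206.
\bibitem[We]{We} T. Weist, \emph{On the recursive construction of indecomposable quiver representations}, arXiv preprint, 2013.
\end{thebibliography}
\end{document}
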